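\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\newtheorem{Defi}[theo]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Ncyl}{\widetilde{N}_{1,\mathrm{cyl}}}
\newcommand{\Ntop}{N_{1,\mathrm{top}}}

\title{On the strong coniveau of rationally connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
For a rationally connected manifold $X$ of any dimension $n$, we determine in every degree the integral homology classes swept out by families of $1$-cycles with smooth base. The only obstruction comes from complex cobordism. It follows that $H^n(X,\Z)$ has strong coniveau $1$ if $n\leq 4$, and for all $n$ if the groups $H^{n-2}(X,\Z)$, $H^{n-4}(X,\Z),\ldots$ are torsion free. With no assumption, it has strong coniveau $1$ after inverting the primes $p\leq (n-1)/2$. This extends a theorem of Voisin on threefolds.
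\end{abstract}

\section{Introduction}

All varieties are complex, and (co)homology has integral coefficients unless otherwise indicated. Rationally connected manifolds are assumed to be projective. Let $X$ be smooth and projective of dimension $n$. The coniveau subgroup $N^cH^j(X)$ consists of the classes which vanish off a closed algebraic subset of codimension $c$. It contains the strong coniveau subgroup $\widetilde N^cH^j(X)$, generated by Gysin images from \emph{smooth} projective varieties of dimension $n-c$. Benoist and Ottem \cite{BO} discovered that the two groups can differ.

Suppose that $X$ is rationally connected. Then $N^1H^j(X)=H^j(X)$ for $j>0$ by \cite{CTV}, and Voisin asked in \cite[Question 3.1]{V} whether $\widetilde N^1H^j(X)=H^j(X)$ as well. For $j>n$ this follows from the Lefschetz hyperplane theorem. For $j<n$ it can fail, by the examples of Ottem and Rennemo \cite{OR}. In the middle degree, she proved the following.

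\begin{theo}[Voisin {\cite[Theorem 0.2]{V}}]\label{theoV}
If $X$ is a rationally connected threefold, then $\widetilde N^1H^3(X)$ surjects onto $H^3(X)/\mathrm{Torsion}$.
\end{theo}

Tian \cite{T1,T2} took care of the torsion, and showed that the two coniveau filtrations agree on $H_3(X)\cong H^{2n-3}(X)$ for all $n$. Hu and Wu \cite{HW1} recently proved that the classes in $H_2(X)$, $H_3(X)$ and $H_4(X)$ are swept out by continuous families of algebraic $1$-cycles; see \cite{HW2} for higher degrees. Together with Tian's theorem, this settles the case of $H_3(X)$ (see also \cite{TX}). In degree $\geq4$ these results bear only on ordinary coniveau, because the families lie in Chow varieties, which can be very singular.

We extend Theorem \ref{theoV} to all dimensions as follows.

\begin{theo}\label{theomain}
Let $X$ be a rationally connected manifold of dimension $n\geq2$.

(i) The group $H^n(X)/\widetilde N^1H^n(X)$ is finite, of exponent bounded in terms of $n$. If a prime $p$ divides its order, then $H^{n-2i(p-1)}(X)$ has $p$-torsion for some $i\geq1$, and in particular $n\geq 2p+1$.

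(ii) One has
$$H^n(X,\Z)=\widetilde N^1H^n(X,\Z)$$
if $n\leq4$, and more generally if $H^{n-2i}(X)$ is torsion free for all $i\geq1$.
\end{theo}

Thus the middle cohomology of every rationally connected fourfold has strong coniveau $1$, torsion included. The same holds for every smooth Fano complete intersection. In dimension $\geq4$, the latter case was obtained in \cite[Theorem 1.13]{V} under an assumption on the variety of lines.

Theorem \ref{theoV} has an equivalent form in terms of cylinder homomorphisms \cite[Corollary 0.3]{V}, and in this form we obtain a complete answer. Let $\Ncyl H_k(X)$ be the group of classes $\Gamma_*\gamma$, where $T$ is smooth projective, $\gamma\in H_{k-2}(T)$ and $\Gamma\in\CH^{n-1}(T\times X)$. Define $\Ntop H_k(X)$ in the same way, replacing $T$ by a finite CW complex $K$, and $\Gamma$ by a complex cobordism class in $MU^{2n-2}(K\times X)$. The second group depends only on the homotopy type of $X$.

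\begin{theo}\label{theocyl}
For every rationally connected manifold $X$ and every $k$,
$$\Ncyl H_k(X,\Z)=\Ntop H_k(X,\Z).$$
\end{theo}

\begin{coro}\label{corocyl}
Let $X$ be a rationally connected manifold and let $k\geq2$.

(i) The image of the fundamental class of a closed stably almost complex $k$-manifold under a continuous map to $X$ belongs to $\Ncyl H_k(X)$. If $k\leq6$, all elements of $\Ncyl H_k(X)$ are of this form.

(ii) The group $H_k(X)/\Ncyl H_k(X)$ is finite, of exponent bounded in terms of $k$. If a prime $p$ divides its order, then $H^{k-2i(p-1)}(X)$ has $p$-torsion for some $i\geq1$, and $k\geq 2p+1$.

(iii) One has $\Ncyl H_k(X)=H_k(X)$ for $k\leq4$. There are Fano manifolds for which this fails when $k=5$.
\end{coro}

We do not know whether Theorem \ref{theomain}(ii) holds for $n\geq5$ without the assumption on torsion. In view of (iii), one should not expect cylinder homomorphisms alone to decide this.

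The proof of Theorem \ref{theocyl} rests on two results. One is the theorem of Koll\'ar and Voisin \cite{KV} on flat pushforwards of products of divisors. The other is Beraldo's recent theorem \cite{Be} comparing holomorphic and continuous spheres in a rationally connected manifold, which builds on the grafting method of \cite{Go,DGX,HW1}. They are stated below as Theorems \ref{theoKV} and \ref{theoBe}.

Applied to $X$ itself, Beraldo's theorem only gives classes coming from double suspensions, which miss for instance the fundamental class of $\PP^2$. We apply it instead to a sequence of auxiliary varieties. The Pontryagin--Thom construction first represents the given class by an algebraic family of cycles of \emph{negative} dimension. We show that every family of cycles of dimension $\leq0$ on $X$ is pulled back from a rationally connected parameter space. Rational curves in that space raise the dimension of the cycles by one, and we repeat until the dimension is $1$.

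Section \ref{secnotions} compares algebraic and topological cylinder classes on an arbitrary projective manifold. The results above are proved in Section \ref{secproof}. Section \ref{seccomp} treats singular parameter spaces and rationally connected fibrations.

\section{Algebraic and topological cylinder classes}\label{secnotions}

In this section $X$ is any connected smooth projective variety of dimension $n$. For a space $K$ and an integer $c$, a class $\xi\in H^{2n-2c}(K\times X)$ defines maps
\begin{equation}\label{eqaction}
\xi_*:H_j(K)\rightarrow H_{j+2c}(X),\qquad
\xi_*\gamma=\pr_{X*}\big(\xi\cap(\gamma\times[X])\big).
\end{equation}
For a continuous map $u:K'\to K$, one has $((u\times\id)^*\xi)_*=\xi_*\circ u_*$. Algebraic cycles and complex cobordism classes act through their images in cohomology.

Let $T$ be a smooth quasiprojective variety, possibly disconnected. We call an element $\Gamma\in\CH^{n-c}(T\times X)$ a \emph{family of $c$-cycles} on $X$ with base $T$. We allow $c$ to be negative. For example, if $Z\subset T$ is closed and smooth of codimension $r$, the graph of a morphism $q:Z\to X$ is a family of $(-r)$-cycles. It acts by the Gysin map $H_j(T)\to H_{j-2r}(Z)$, followed by $q_*$.

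Every family extends to a smooth compactification of its base. Hence the group $\Ncyl H_k(X)$ of \cite[Definition 1.1]{V} contains $\Gamma_*H_{k-2}(T)$ for all families $\Gamma$ of $1$-cycles with smooth quasiprojective base. By \cite[Lemma 1.2]{V}, its elements come from smooth projective varieties of dimension $k-1$. In particular,
\begin{equation}\label{eqcylconiv}
\Ncyl H_n(X)\subset\widetilde N^1H^n(X)
\end{equation}
under Poincar\'e duality.

\begin{Defi}\label{defitop}
We denote by $\Ntop H_k(X)$ the set of classes $\xi_*\gamma$, where $K$ is a finite CW complex, $\xi\in MU^{2n-2}(K\times X)$ and $\gamma\in H_{k-2}(K)$.
\end{Defi}

Taking disjoint unions shows that this set is a subgroup of $H_k(X)$. We will use the following description of it. Poincar\'e duality in complex cobordism (see \cite[Part III]{Ad}) identifies the function spectrum $F(X_+,MU)$ with $\Sigma^{-2n}X_+\wedge MU$, compatibly with ordinary Poincar\'e duality. Therefore
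\begin{equation}\label{eqduality}
MU^{2n-2}(K\times X)\cong\varinjlim_r\,[K_+\wedge S^{2r+2},\,X_+\wedge MU(r)].
\end{equation}
Here $X_+\wedge MU(r)$ is the Thom space of the universal bundle over $X\times BU(r)$. If $\xi$ corresponds to a map $\hat\xi$ under (\ref{eqduality}), then
\begin{equation}\label{eqthom}
\xi_*\gamma=\pr_{X*}\,t\,\hat\xi_*(\Sigma^{2r+2}\gamma),
\end{equation}
where $\Sigma$ is the suspension isomorphism and $t$ is the Thom isomorphism in homology. This description involves only the homotopy type of $X$.

The first part of the next lemma is the cobordism obstruction to algebraicity, as used in \cite{To} and \cite{BO}.

\begin{lemm}\label{lemmtop}
(i) One has $\Ncyl H_k(X)\subset\Ntop H_k(X)$.

(ii) For $k\geq2$, the image of $MU_k(X)\to H_k(X)$ is contained in $\Ntop H_k(X)$. The two groups are equal if $2\leq k\leq6$.
\end{lemm}
\begin{proof}
(i) By resolution of singularities, the class of an algebraic cycle on a smooth projective variety lifts to complex cobordism. Apply this to $T\times X$ and take $K=T$.

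(ii) An element of $MU_k(X)$ is given by a map $S^{k+2r}\to X_+\wedge MU(r)$. Let $K=S^{k-2}$, or a point if $k=2$. Compose with the collapse $K_+\wedge S^{2r+2}\to S^{k+2r}$ and apply (\ref{eqthom}) to $\gamma=[K]$. This gives the inclusion.

Conversely, every homology class of degree $\leq4$ is represented by a closed oriented manifold, and such a manifold is stably almost complex. So for $k\leq 6$ the class $\gamma$ of Definition \ref{defitop} lifts to $MU_{k-2}(K)$. Formula (\ref{eqaction}), read in complex bordism, then lifts $\xi_*\gamma$ to $MU_k(X)$.
\end{proof}

We also need a classical property of the map from bordism to homology.

\begin{lemm}\label{lemmAH}
The cokernel of $MU_k(X)\to H_k(X)$ is finite, of exponent bounded in terms of $k$. If a prime $p$ divides its order, then $H^{k-2i(p-1)}(X)$ has $p$-torsion for some $i\geq1$.
\end{lemm}
\begin{proof}
The stable Hurewicz map factors through $MU_k(X)$. By the Atiyah--Hirzebruch spectral sequence, its cokernel is killed by the product of the orders of the stable homotopy groups $\pi_1^s,\ldots,\pi^s_{k-1}$. This proves the first assertion.

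After localization at $p$, we may replace $MU$ by its Brown--Peterson summand $BP$ (see \cite[Part II]{Ad}). The coefficient groups $BP_b$ are free $\Z_{(p)}$-modules, and vanish unless $b$ is a nonnegative multiple of $2(p-1)$. The spectral sequence
$$E^2_{a,b}=H_a(X)\otimes BP_b\Longrightarrow BP_{a+b}(X)$$
degenerates over $\mathbb{Q}$, so its differentials have torsion image. Suppose that $H_a(X)$ has no $p$-torsion. By induction on $r$, the group $E^r_{a,b}$ is then a subgroup of the torsion free group $E^2_{a,b}$, and no nonzero differential arrives in column $a$.

The differentials leaving $E^r_{k,0}$ can be nonzero only if they arrive in a column $a=k-1-2i(p-1)$ with $i\geq1$. Since $H_a(X)$ and $H^{a+1}(X)$ have isomorphic torsion subgroups, the second assertion follows.
\end{proof}

\section{Proof of Theorems \ref{theomain} and \ref{theocyl}}\label{secproof}

\subsection{Thom spaces and cycles of negative dimension}

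Our first step realizes the Thom isomorphism by an algebraic family. The variety $T$ below is modeled on the affine quadrics which serve as algebraic spheres in \cite{ADF}.

\begin{prop}\label{propthom}
Let $q:P\to X$ be a morphism of connected smooth projective varieties and let $E$ be an algebraic vector bundle on $P$. After adding a trivial bundle to $E$, and denoting by $r$ the new rank, there exist a smooth affine variety $T$, a family $\Gamma$ of $(-r)$-cycles on $X$ with base $T$, and a continuous map $\theta:\Th(E)\to T$ such that
$$\Gamma_*\circ\theta_*=q_*\circ t:\widetilde H_{j+2r}(\Th(E))\rightarrow H_j(X)\qquad\text{for all }j.$$
\end{prop}
\begin{proof}
By Jouanolou's device, there is an affine space bundle $J\to P$ with $J$ affine. We keep the notation $E$ for the pullbacks of $E$. Choose a vector bundle $F$ on $J$ such that $F\oplus T_J\oplus E\cong\OO^a$, and let $Z$ be its total space. Then $Z$ is smooth and affine, $Z\to P$ is a homotopy equivalence, and $T_Z\oplus E\cong\OO^a$.

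Take a closed embedding $Z\subset\A^b$, $b\geq1$, with normal bundle $N$. The normal bundle of $Z$ in $\A^m$, $m=a+b$, is
$$N\oplus\OO^a\cong N\oplus T_Z\oplus E\cong\OO^b\oplus E.$$
We replace $E$ by $\OO^b\oplus E$. If $V$ is a closed tubular neighborhood of $Z$ in $\A^m$, then $\Th(E)$ is homotopy equivalent to $V\cup\mathrm{Cone}(\partial V)$, compatibly with the Thom isomorphisms.

Let $f_1,\ldots,f_l$ generate the ideal of $Z$ in $\A^m$, and put
$$T=\Big\{(x,y,z)\in\A^m\times\A^l\times\A^1:\ \sum_i y_if_i(x)=z(1-z)\Big\}.$$
The projection $T\to\A^m$ is smooth, since the $f_i$ and $1-2z$ have no common zero on $T$. The inverse image of $Z$ has two connected components, given by $z=0$ and $z=1$. Let $Z_0\cong Z\times\A^l$ be the first one. It is smooth of codimension $r$ in $T$. We take for $\Gamma$ the graph of $Z_0\to Z\to P\to X$.

The section $x\mapsto(x,0,0)$ maps $V$ to $T$. It is transverse to $Z_0$, and the inverse image of $Z_0$ is $Z$. Its restriction to $\partial V$ is null-homotopic in $T\setminus Z_0$. Indeed, the formulas
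$$y_i=s(1-s)\frac{\overline{f_i(x)}}{\sum_j|f_j(x)|^2},\qquad z=s,\qquad 0\leq s\leq1,$$
move it, without meeting $Z_0$, into the contractible subset $\A^m\times\{0\}\times\{1\}$ of $T\setminus Z_0$.

We thus get a map $\theta:V\cup\mathrm{Cone}(\partial V)\to T$ which sends the cone to $T\setminus Z_0$. It pulls back the Thom class in $H^{2r}(T,T\setminus Z_0)$ to the Thom class in $H^{2r}(V,\partial V)$. The proposition follows from the naturality of the cap product.
\end{proof}

\subsection{Rationally connected parameter spaces}

We use the main theorem of \cite{KV} in the following form.

\begin{theo}[Koll\'ar--Voisin]\label{theoKV}
The Chow groups of a smooth complex projective variety $S$ are generated by the classes $\phi_*(D_1\cdots D_e)$, where $Y$ is smooth projective, $\phi:Y\to S$ is flat, and the $D_i$ are divisors on $Y$.
\end{theo}

\begin{lemm}\label{lemmfinite}
Let $T$ and $X'$ be connected smooth projective varieties, and let $d=\dim T$. Then $\CH_d(T\times X')$ is generated by the classes $\phi_*[Z]$, where $Z$ is smooth projective of pure dimension $d$ and $\phi:Z\to T\times X'$ is a morphism such that $Z\to T$ is finite.
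\end{lemm}
\begin{proof}
Consider a generator $\phi_*(D_1\cdots D_e)$ as in Theorem \ref{theoKV}, with $Y$ connected. The map $Y\to T$ is flat, so its fibers have dimension $\dim Y-d=e$. By multilinearity, we may assume that each $D_i$ is a sum of $d+1$ very ample divisors. The sections of $\OO(D_i)$ then separate any $d+1$ points. Hence those vanishing on a given subvariety of positive dimension form a subspace of codimension $>d$.

We choose general members of $|D_1|,\ldots,|D_e|$ in turn. Suppose that the intersection $Y_i$ of the first $i<e$ of them is smooth, with fibers over $T$ of dimension $\leq e-i$. Consider the pairs $(t,s)\in T\times H^0(Y,\OO(D_{i+1}))$ such that $s$ vanishes on an $(e-i)$-dimensional component of the fiber of $Y_i$ over $t$. They form a closed subset whose fibers over $T$ have codimension $>d$, so a general $s$ occurs in no such pair. Thus the fibers of $Y_{i+1}\to T$ have dimension $\leq e-i-1$, and $Y_{i+1}$ is smooth by Bertini's theorem. Take $Z=Y_e$.
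\end{proof}

The next proposition is the only step in the proof of Theorem \ref{theocyl} which requires $X$ to be rationally connected. The use of finite local complete intersections in it is suggested by their role as a model for algebraic cobordism in \cite{EHKSY}.

\begin{prop}\label{propfactor}
Let $X$ be a rationally connected manifold. Let $\Gamma$ be a family of $c$-cycles on $X$, with $c\leq0$, whose base $T$ is connected, smooth and projective. Then there exist a rationally connected manifold $R$, a morphism $u:T\to R$, and a family $\Gamma_R$ of $c$-cycles on $X$ with base $R$, such that
$$\Gamma=(u\times\id)^*\Gamma_R.$$
\end{prop}
\begin{proof}
Put $r=-c$ and $X'=X\times\PP^r$. The cycle $\Gamma\times\PP^r$ on $T\times X'$ has dimension $\dim T$. By Lemma \ref{lemmfinite},
$$\Gamma\times\PP^r=\sum_i n_i\,\phi_{i*}[Z_i]\quad\text{in }\CH(T\times X'),$$
with $Z_i$ smooth and finite over $T$, of degree $d_i$. A finite morphism between smooth varieties of the same dimension is flat, and its fibers are local complete intersections. Choose embeddings $Z_i\subset\PP^m$ and put $W=X'\times\PP^m$. Then $Z_i\subset T\times W$ defines a morphism $u_i:T\to H_i$, where $H_i$ is the open subset of the Hilbert scheme of $W$ parameterizing local complete intersections of length $d_i$.

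A finite local complete intersection in $W$ has unobstructed deformations, so $H_i$ is smooth. It also deforms to a reduced subscheme, by adding small general constants to its local equations. Hence $H_i$ is irreducible, and it is dominated by an open subset of $W^{d_i}$. As $W$ is rationally connected, so is any smooth projective compactification $R_i$ of $H_i$.

Let $\mathcal Z_i\subset R_i\times W$ be the closure of the universal subscheme. Since $u_i$ takes values in $H_i$, over which $\mathcal Z_i$ is flat, we have $(u_i\times\id)^*[\mathcal Z_i]=[Z_i]$. Let $h$ be the hyperplane class of the factor $\PP^r$, and let $\Gamma_i$ be the pushforward of $h^r\cdot[\mathcal Z_i]$ to $R_i\times X$. This pushforward commutes with base change along $u_i$. Therefore
$$\sum_in_i\,(u_i\times\id)^*\Gamma_i=\pr_{T\times X*}\big(h^r\cdot(\Gamma\times\PP^r)\big)=\Gamma.$$
We take $R=\prod_iR_i$, $u=(u_i)_i$ and $\Gamma_R=\sum_in_i(\pr_i\times\id)^*\Gamma_i$.
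\end{proof}

\subsection{Raising the dimension of the cycles}

Let $R$ be a rationally connected manifold of positive dimension and let $x\in R$ be a very general point. Denote by $\mathrm{Hol}_x\subset\mathrm{Top}_x$ the spaces of holomorphic and of continuous maps $\PP^1\to R$ sending $0$ to $x$, with the compact-open topology. As $x$ is very general, every member of $\mathrm{Hol}_x$ is free. It is therefore a smooth point of $\mathrm{Mor}(\PP^1,R)$.

Let $\rho\in\mathrm{Hol}_x$ be very free, with $\rho(\infty)=x$. Attaching $\rho$ to a sphere defines a self-map of $\mathrm{Top}_x$. Attaching $\rho$ and smoothing the node defines a self-map of $\mathrm{Hol}_x$. These maps commute with the inclusion up to homotopy. Write $\mathrm{Top}_x^+$ and $\mathrm{Hol}_x^+$ for their mapping telescopes.

\begin{theo}[Beraldo {\cite[Theorem 1.3.1]{Be}}]\label{theoBe}
For a suitable choice of $\rho$, the map $\mathrm{Hol}_x^+\to\mathrm{Top}_x^+$ is a weak homotopy equivalence.
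\end{theo}

We view reduced homology as the kernel of the map to the homology of a point.

\begin{coro}\label{coroBe}
Let $A$ be a finite pointed CW complex and let $g:A\wedge S^2\to R$ be continuous. There exist a smooth quasiprojective variety $M$, a morphism $\ev:M\times\PP^1\to R$ and a continuous map $g':A\to M$ such that
$$\ev_*(g'_*a\times[\PP^1])=g_*(\Sigma^2a)\qquad\text{for all }a\in\widetilde H_*(A).$$
\end{coro}
\begin{proof}
For a map $s:A\to\mathrm{Top}_x$ and $a\in\widetilde H_*(A)$, let $s_\#a$ be the image of $a\times[\PP^1]$ under the associated map $A\times\PP^1\to R$. This class depends only on the homotopy class of $s$. Attaching $\rho$ adds to it the image of $a\times[\PP^1]$ under $\rho\circ\pr_{\PP^1}$, which is zero because $a$ is reduced. Since $A$ is compact, it follows that $s_\#$ depends only on the homotopy class of $s$ in $\mathrm{Top}_x^+$, at whichever stage of the telescope $s$ is placed.

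After a homotopy, $g$ sends the base point to $x$. Its adjoint $s:A\to\mathrm{Top}_x$ satisfies $s_\#a=g_*(\Sigma^2a)$. By Theorem \ref{theoBe} and the compactness of $A$, the map $s$ is homotopic in $\mathrm{Top}_x^+$ to a map $g':A\to\mathrm{Hol}_x$ placed at some finite stage. So $g'_\#=s_\#$. We take for $M$ the union of the finitely many components of the smooth locus of $\mathrm{Mor}(\PP^1,R)$ which meet $g'(A)$.
\end{proof}

\begin{prop}\label{propraise}
Let $X$ be a rationally connected manifold and let $\Gamma$ be a family of $c$-cycles on $X$, $c\leq0$, with smooth quasiprojective base $T$. Let $A$ be a finite pointed CW complex and let $g:A\wedge S^2\to T$ be continuous. Then there exist a family $\Gamma'$ of $(c+1)$-cycles on $X$, with smooth quasiprojective base $T'$, and a continuous map $g':A\to T'$, such that
$$\Gamma'_*g'_*a=\Gamma_*g_*(\Sigma^2a)\qquad\text{for all }a\in\widetilde H_*(A).$$
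\end{prop}
\begin{proof}
Since $A\wedge S^2$ is connected, we may assume that $T$ is connected. We may also assume that it is projective, by compactifying. Let $u:T\to R$ and $\Gamma_R$ be given by Proposition \ref{propfactor}. We can arrange that $\dim R>0$ by multiplying $R$ by $\PP^1$. Corollary \ref{coroBe}, applied to $u\circ g$, provides $M$, $\ev$ and $g'$. Put $T'=M$ and
$$\Gamma'=\pr_{M\times X*}(\ev\times\id)^*\Gamma_R\in\CH^{n-c-1}(M\times X).$$
By the projection formula,
$$\Gamma'_*g'_*a=\Gamma_{R*}\,\ev_*(g'_*a\times[\PP^1])=\Gamma_{R*}u_*g_*(\Sigma^2a)=\Gamma_*g_*(\Sigma^2a).$$
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{theocyl}]
One inclusion is Lemma \ref{lemmtop}(i). For the other, let $\alpha=\xi_*\gamma$ be as in Definition \ref{defitop}. We identify $H_*(K)$ with $\widetilde H_*(K_+)$. For $j\geq0$, consider the following assertion.

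\medskip
\noindent $(*_j)$ \emph{There exist a family $\Gamma$ of $(1-j)$-cycles on $X$, with smooth quasiprojective base $T$, and a continuous map $g:K_+\wedge S^{2j}\to T$, such that $\alpha=\Gamma_*g_*(\Sigma^{2j}\gamma)$.}
\medskip

Represent $\xi$ by a map $\hat\xi$ as in (\ref{eqduality}). Its source is compact, so it takes values in $\Th(E)$, where $E$ is the pullback to $P=X\times G$ of the tautological bundle of rank $r$ on a finite-dimensional Grassmannian $G$. We may add a trivial bundle to $E$, increasing $r$ and suspending $\hat\xi$ accordingly; formula (\ref{eqthom}) remains valid. Proposition \ref{propthom} then gives $T$, $\Gamma$ and $\theta$ such that
$$\alpha=\Gamma_*(\theta\circ\hat\xi)_*(\Sigma^{2r+2}\gamma).$$
Thus $(*_{r+1})$ holds.

For $j\geq1$ we have $1-j\leq0$. So Proposition \ref{propraise}, with $A=K_+\wedge S^{2j-2}$, shows that $(*_j)$ implies $(*_{j-1})$. Hence $(*_0)$ holds, and $\alpha\in\Ncyl H_k(X)$.
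\end{proof}

\begin{proof}[Proof of Corollary \ref{corocyl}]
Part (i) follows from Theorem \ref{theocyl} and Lemma \ref{lemmtop}(ii).

By (i), the group $H_k(X)/\Ncyl H_k(X)$ is a quotient of the cokernel studied in Lemma \ref{lemmAH}. A rationally connected manifold is simply connected, so $H^j(X)$ is torsion free for $j\leq2$. If $H^{k-2i(p-1)}(X)$ has torsion for some $i\geq1$, we therefore have $k-2(p-1)\geq3$, that is, $k\geq2p+1$. This proves (ii), and also the first assertion of (iii).

Ottem and Rennemo \cite[Section 5]{OR} give Fano manifolds $X$, of dimension $\geq6$, with a $2$-torsion class $a\in H^3(X)$ whose reduction modulo $2$ satisfies $\bar a^2\neq0$. Put $v=Sq^2\bar a\in H^5(X,\Z/2)$. Then
$$Sq^1v=Sq^3\bar a=\bar a^2\neq0,$$
so $v$ is not the reduction of an integral class. By the universal coefficient theorem, a class modulo $2$ which vanishes on $H_5(X)$ is such a reduction. Hence there is a class $\alpha\in H_5(X)$ with $\langle v,\alpha\rangle\neq0$.

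On the other hand, let $g:M\to X$ be a map from a closed stably almost complex $5$-manifold. By Wu's formula, $g^*v$ is the reduction of $c_1(M)\cup g^*a$. This product is a torsion element of the free group $H^5(M)$, so it vanishes. Thus $\alpha\neq g_*[M]$, and $\alpha\notin\Ncyl H_5(X)$ by (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}]
By (\ref{eqcylconiv}), the group $H^n(X)/\widetilde N^1H^n(X)$ is a quotient of $H_n(X)/\Ncyl H_n(X)$. So (i) follows from Corollary \ref{corocyl}(ii) with $k=n$. Part (ii) follows from (i).
\end{proof}

\section{Complements and an open question}\label{seccomp}

By Theorem \ref{theocyl} and (\ref{eqthom}), every continuous map between rationally connected manifolds preserves the subgroups $\Ncyl H_k$. In particular, they form a local system in any smooth projective family of rationally connected manifolds. The stable birational invariants $H_k/\Ncyl H_k$ of \cite[Proposition 1.4]{V} are therefore constant in such a family.

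Voisin also considers families of semistable curves over \emph{singular} bases. For rationally connected $X$, she shows that their cylinder classes lie in $\Ncyl$ in degree $3$, and also for bases with isolated singularities \cite[Theorem 0.7, Proposition 3.4]{V}. The general case is part of \cite[Question 3.3]{V}, and it follows from our theorem.

\begin{prop}
Let $X$ be a rationally connected manifold. Let $p:Y\to Z$ be a flat projective family of nodal curves over a quasiprojective variety $Z$ with arbitrary singularities, and let $f:Y\to X$ be a morphism. Then $f_*p^*H_{k-2}(Z)\subset\Ncyl H_k(X)$ for all $k$.
\end{prop}
\begin{proof}
Embed $Y$ in $Z\times\PP^m$ so that $H^1(Y_z,\OO(1))=0$ for all $z$. The nodal curves with this property form a smooth open subset $H$ of the Hilbert scheme of $\PP^m$, and the universal curve $\mathcal C\subset H\times\PP^m$ has smooth total space. Let $K\subset Z$ be a finite subcomplex carrying a given class $\gamma\in H_{k-2}(Z)$. The Thom class of $\mathcal C$ pulls back to a class $\tau\in MU^{2m-2}(K\times\PP^m)$ with support in $Y_K=p^{-1}(K)$. One has
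$$p^*\gamma=\tau\cap(\gamma\times[\PP^m]).$$

Extend $f$ continuously to a neighborhood of $Y_K$ in $K\times\PP^m$, and let $[\Delta_X]\in MU^{2n}(X\times X)$ be the class of the diagonal. By excision, $\tau\cdot(f\times\id)^*[\Delta_X]$ is a cobordism class on $K\times\PP^m\times X$. Its pushforward $\xi\in MU^{2n-2}(K\times X)$ satisfies $\xi_*\gamma=f_*p^*\gamma$. Now apply Theorem \ref{theocyl}.
\end{proof}

Theorem \ref{theocyl} also has a relative version.

\begin{prop}
Let $f:X\to B$ be a surjective morphism of connected smooth projective varieties, with rationally connected general fiber, which admits a rational section $\sigma$. A class $\alpha\in H_k(X)$ belongs to $\Ncyl H_k(X)$ if and only if $\alpha\in\Ntop H_k(X)$ and $f_*\alpha\in\Ncyl H_k(B)$.
\end{prop}
\begin{proof}
Correspondences can be composed, both in Chow groups and in cobordism. So families of $0$-cycles with smooth projective base preserve the subgroups $\Ncyl$ and $\Ntop$. With Lemma \ref{lemmtop}(i), this shows that the conditions are necessary.

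Choose a finite morphism $q:B\to\PP^d$, $d=\dim B$. Let $U\subset\PP^d$ be a dense open set over which $q$ is \'etale, $f$ is smooth and $\sigma$ is defined. Let $R^0\to U$ be the Weil restriction of $X_U$ along $q$; its fiber over $t$ is $\prod_{q(b)=t}X_b$. A smooth projective compactification $R$ of $R^0$ is rationally connected by \cite{GHS}. We define three families of $0$-cycles over $U$, and extend them by taking closures:
\begin{itemize}
\item $\Gamma$, from $R$ to $X$, sends a tuple $(x_b)_b$ to $\sum_bx_b$;
\item $\Theta$, from $B$ to $X$, sends $b$ to the sum of the $\sigma(b')$, where $b'\neq b$ and $q(b')=q(b)$;
\item $I$, from $X$ to $R$, sends $x\in X_b$ to the tuple formed by $x$ and these points $\sigma(b')$.
\end{itemize}
The class $\Gamma\circ I-\Delta_X-\Theta\circ f$ vanishes on $X_U\times X$. It is thus represented by a cycle none of whose components dominates the first factor. Resolving the projection of such a component, we see that its action on homology factors through $\Lambda_*$, where $\Lambda$ is a family of $c$-cycles with $c\geq1$ and smooth projective base $T$. The image of $\Lambda_*$ lies in $\Ncyl$: apply the family of $1$-cycles $\Lambda\times\{\mathrm{pt}\}$, with base $T\times\PP^{c-1}$, to the classes $\gamma\times[\PP^{c-1}]$. Hence
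$$\alpha\equiv\Gamma_*I_*\alpha-\Theta_*f_*\alpha\quad\text{modulo }\Ncyl H_k(X).$$
If $\alpha\in\Ntop H_k(X)$, then $I_*\alpha\in\Ncyl H_k(R)$ by Theorem \ref{theocyl}. So the conditions are sufficient.
\end{proof}

If $B$ is a curve, a section exists by \cite{GHS}, and $\Ncyl H_k(B)=H_k(B)$ for $k\geq2$. Thus Theorem \ref{theocyl} holds for all rationally connected fibrations over a curve.

We end with the case that our method leaves open.

\begin{question}
Is $H^n(X,\Z)=\widetilde N^1H^n(X,\Z)$ for every rationally connected manifold of dimension $n\geq5$?
\end{question}

By Theorem \ref{theomain}, a counterexample of dimension $5$ would have $2$-torsion in $H^3(X,\Z)$. By Corollary \ref{corocyl}(i), the only classes in doubt there are those which are not represented by a stably almost complex manifold, and none of them is swept out by a family of $1$-cycles with smooth base.

\end{document}
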